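# Krylov subspaces and two transitivity problems of Halmos

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer Problem 3 of Halmos's *Ten problems in Hilbert space* in the negative. There is an invertible Hilbert space operator that has a nontrivial closed invariant subspace while its inverse has none. It can be taken to be a contraction arbitrarily close to the bilateral shift. The invariant subspace is the closed Krylov subspace of an inverse problem that is not Krylov solvable. A second, independent argument with Krylov subspaces gives three closed subspaces that are simultaneously invariant only under scalars. This settles Halmos's problem on the smallest transitive lattice.

## 1. Results and background

Hilbert spaces are complex and separable, operators are bounded unless stated otherwise, and inner products are linear in the first variable. An operator is *transitive* if its only closed invariant subspaces are $\{0\}$ and the whole space. The *Krylov subspace* of $A$ and $g$ is
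$$\mathcal K(A,g)=\operatorname{span}\{g,Ag,A^2g,\dots\}.$$

### 1.1 Halmos's third problem

Problem 3 of [Ha1] asks whether the inverse of an invertible intransitive operator must be intransitive.

Foias, Jung, Ko and Pearcy [FJKP] related this question to the invariant subspace problem. Fang, Hou, Jiang and Zhang [FHJZ] reduced it to operators of "conjugate bi-geometric form". The most recent work gives affirmative answers for special classes [JJW, JW, P].

The invariant subspace problem itself was answered negatively by Anthropic in December 2026 [An]. Mathur and Gupta [MG] extended that construction, which is built from nilpotent matrices, to $L^p$.

The existence of a transitive operator does not by itself answer Problem 3. If $0$ lies in the unbounded component of the resolvent set of $T$, then $T$ and $T^{-1}$ have the same invariant subspaces, by Runge's theorem. This covers every invertible translate of a quasinilpotent operator. The spectrum of a counterexample must separate $0$ from $\infty$.

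Let $Ue_n=e_{n+1}$ be the bilateral shift on $\ell^2(\mathbb Z)$, and let $\ell^2_+$ be the closed span of $\{e_n:n\ge0\}$. Our main result is the following.

**Theorem A.** *For every $\varepsilon>0$ there are an invertible operator $A$ on $\ell^2(\mathbb Z)$ and a vector $g$ such that*

1. *$\|A\|\le1$ and $\|A-U\|<\varepsilon$;*
2. *$\overline{\mathcal K(A,g)}=\ell^2_+$, so that $\ell^2_+$ is invariant under $A$;*
3. *$A^{-1}$ is transitive.*

In particular, $\|A\|\,\|A^{-1}\|$ can be arbitrarily close to $1$. It cannot equal $1$, since $A$ would then be a multiple of a unitary.

### 1.2 The smallest transitive lattice

A family of linear subspaces is *transitive* if only scalar operators leave all its members invariant. Halmos [Ha1] found a transitive lattice of closed subspaces with five nontrivial members. Harrison, Radjavi and Rosenthal [HRR] found one with four.

The case of three has remained open; see [HLR, DWY, EW]. Hadwin, Longstaff and Rosenthal [HLR] obtained three using non-closed subspaces. Among dense operator ranges, a transitive family of five was known [Lo].

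**Theorem B.** *A separable infinite-dimensional Hilbert space contains*

1. *a transitive pair of dense operator ranges;*
2. *a transitive triple of closed subspaces, any two of which have zero intersection and dense sum.*

Three is optimal. Given two nontrivial closed subspaces, a rank-one operator that maps into the first and vanishes on the second leaves both invariant. Theorem B also gives an infinite-dimensional indecomposable system of three subspaces, whose existence Enomoto and Watatani asked about [EW].

### 1.3 Method and credit

Caruso and Michelangeli [CM], continuing work with Novati [CMN], call the problem $Af=g$ *Krylov solvable* if it has a solution in $M=\overline{\mathcal K(A,g)}$. For invertible $A$, the obstruction is a nonzero *Krylov intersection* $M\cap A(M^\perp)$. Their basic example of failure is the bilateral shift.

Krylov solvability is related to Problem 3. If $Af=g$ is Krylov solvable, then $M$ is invariant under $A^{-1}$ as well as under $A$. We must therefore construct a problem that is not Krylov solvable. We obtain it as a limit of finite-dimensional problems, although each of those is Krylov solvable. Along the way we keep a vector that is almost orthogonal to the Krylov subspace, and we drive the error to zero. The correction step, Lemma 3, is in the spirit of Wolff's series [Wo] and Brown's iteration [Br].

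To make the inverse transitive we use the scheme of [An], as presented in [MG]. It consists of a tower of matrices with "Split" and "Reach" properties, followed by a fibrewise argument. We need a different inductive step, because we must insert normal summands whose spectra surround the origin. That step rests on Lemma 1, a finite-dimensional relative of Herrero's theorem on normal limits of nilpotents [He]. No result of [An] or [MG] is assumed.

Theorem B involves closures of Krylov subspaces in graph norms, which also appear in [CM]. The deduction of its second part from its first goes back to [HLR].

## 2. Three lemmas

Fix $0<\kappa<1$ and put
$$\lambda=1+\tfrac\kappa2,\qquad \rho_0=1+\tfrac\kappa4,\qquad \Sigma=\{|z|\le\rho_0\}\cup[\rho_0,\lambda].$$
Write $\|p\|_\Sigma=\max_\Sigma|p|$. A *matrix* is an operator on a finite-dimensional Hilbert space. Direct sums are orthogonal, and $E^\perp=I-E$ for a projection $E$.

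If $\|X\|,\|Y\|\le2$, then $\|X^k-Y^k\|\le k2^{k-1}\|X-Y\|$. This gives the following dimension-free fact.

**(C)** For every finite set $\mathcal P$ of polynomials and every $\gamma>0$, there is $\theta>0$ such that $\|p(X)-p(Y)\|\le\gamma$ whenever $p\in\mathcal P$, $\|X\|,\|Y\|\le2$ and $\|X-Y\|\le\theta$.

**Lemma 1 (merging eigenvalues).** *Let $\Gamma\subset\mathbb C$ be compact and connected, with $\lambda\in\Gamma$. Let $r$ be a matrix with $\sigma(r)\subset\Gamma$, and let $\theta>0$. There are a normal matrix $D$ with $\sigma(D)\subset\Gamma$ and a matrix $r'$ with $\sigma(r')=\{\lambda\}$ such that $\|r'-r\oplus D\|<\theta$.*

*Proof.* Put $\beta=\theta/2$. Let $\Lambda_j$ be the set of points joined to $\lambda$ by a chain in $\Gamma$ of at most $j$ steps, each of length less than $\beta$. Then $\Lambda_0=\{\lambda\}$. By connectedness, $\sigma(r)\subset\Lambda_k$ for some $k\ge1$.

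Choose an integer $m>4k^2$. Let $J$ be the nilpotent Jordan block on $\mathbb C^m$, and let $E$ be the orthogonal projection onto $\mathbb C(1,\dots,1)$. Then $\|(J-I)E\|=\|E(J-I)\|=m^{-1/2}$. Hence $J_0=E+E^\perp JE^\perp$ satisfies
$$\|J-J_0\|=\|(J-I)E+E(J-I)E^\perp\|\le2m^{-1/2}.$$

Let $b$ be any matrix with $\sigma(b)\subset\Lambda_j$, where $j\ge1$. In a suitable orthonormal basis, $b=\Delta+N$ with $\Delta$ diagonal and $N$ strictly upper triangular. Choose a diagonal matrix $\Delta'$ with entries in $\Lambda_{j-1}$ and $\|\Delta-\Delta'\|\le\beta$. Set
$$b'=\Delta'\otimes I+(\Delta-\Delta')\otimes J+N\otimes E.$$
This matrix is block upper triangular, with diagonal blocks $\Delta'_{ii}I+(\Delta_{ii}-\Delta'_{ii})J$. Thus $\sigma(b')\subset\Lambda_{j-1}$.

Replacing $J$ by $J_0$ changes $b'$ by at most $2\beta m^{-1/2}$ and produces
$$b\otimes E+\big(\Delta'\otimes E^\perp+(\Delta-\Delta')\otimes E^\perp JE^\perp\big).$$
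This has the form $b\oplus R$, where $R$ is within $\beta$ of a normal matrix with spectrum in $\Gamma$.

Apply this procedure $k$ times, starting from $r$. We get $r'$ with spectrum $\{\lambda\}$ and
$$\|r'-r\oplus R_1\oplus\dots\oplus R_k\|\le2k\beta m^{-1/2}<\beta.$$
Replace each $R_i$ by its normal approximant. Since the sum is direct, this costs at most $\beta$ in total. ∎

**Lemma 2 (small interpolating polynomials).** *Let $r$ be a matrix with $\sigma(r)\subset(\rho_0,\lambda]$. Let $q$ be a polynomial vanishing on $\sigma(r)$, and let $\gamma>0$. There is a polynomial $p$ vanishing on $\sigma(r)$ with $p(r)=q(r)$ and $\|p\|_\Sigma\le\gamma$.*

*Proof.* Let $\chi$ be the characteristic polynomial of $r$. Choose a continuous $\phi:\Sigma\to[0,1]$ that vanishes near $\sigma(r)$, equals $1$ on $\{|z|\le\rho_0\}$, and equals $1$ wherever $|q|\ge\gamma/2$.

The function $\phi q/\chi$, taken to be zero near $\sigma(r)$, is continuous on $\Sigma$ and holomorphic in its interior. The complement of $\Sigma$ is connected, so by Mergelyan's theorem this function is a uniform limit of polynomials on $\Sigma$. Choose a polynomial $u$ with $|\phi q-\chi u|\le\gamma/2$ on $\Sigma$, and put $p=q-\chi u$. Then $p$ vanishes on $\sigma(r)$ and $p(r)=q(r)$. On $\Sigma$ we have $|p|\le(1-\phi)|q|+\gamma/2\le\gamma$. ∎

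**Lemma 3 (correction).** *Let $G$ be holomorphic near the closed unit disc, with $\max_{|z|\le1}|G(z)|<\eta$, and let $\eta'>0$. There are $\rho\in(1,\rho_0)$, a diagonal matrix $D'$ with spectrum in $\{|z|=\rho\}$, and vectors $u,v$ of norm at most $\sqrt\eta$ such that*
$$\max_{|z|\le1}\big|G(z)+\langle(D'-z)^{-1}u,v\rangle\big|<\eta'.$$

*Proof.* Choose $\rho$ so close to $1$ that $G$ is holomorphic near $\{|z|\le\rho\}$ and $\rho\max_{|w|=\rho}|G(w)|<\eta$. For $1\le j\le m$, put $w_j=\rho e^{2\pi ij/m}$ and $c_j=w_jG(w_j)/m$. Then $\sum|c_j|<\eta$.

The sums $\sum_jc_j/(w_j-z)$ are Riemann sums for Cauchy's integral. They converge to $G(z)$ uniformly for $|z|\le1$. Take $m$ large and $D'=\operatorname{diag}(w_j)$. Choose $u,v$ with $|u_j|=|v_j|=|c_j|^{1/2}$ and $u_j\overline{v_j}=-c_j$. ∎

## 3. The inductive step

A *block* is a matrix $t$ with
$$\sigma(t)=\{\lambda\},\qquad\|t\|<2,\qquad\|t^{-1}\|<1.$$
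To a block we associate the compact set
$$\mathcal N(t)=\{p(t):\ p\text{ a polynomial},\ p(\lambda)=0,\ \|p(t)\|\le1\}.$$

For any invertible matrix $t$ with $\|t^{-1}\|<1$, define the *Krylov defect*
$$d(t;x,y)=\max_{|z|\le1}|\langle(t-z)^{-1}x,y\rangle|.$$
Since $(t-z)^{-1}=\sum_{k\ge1}z^{k-1}t^{-k}$, Cauchy's estimate gives
$$|\langle t^{-k}x,y\rangle|\le d(t;x,y)\qquad(k\ge1).\tag{1}$$
The defect vanishes exactly when $y\perp\mathcal K(t^{-1},t^{-1}x)$.

**Proposition 4.** *Let $t$ be a block on $K$, let $x,y\in K$ satisfy $d(t;x,y)<\eta$, and let $\eta',\gamma,\nu>0$. There are a normal matrix $D$ on a space $L$, with $\sigma(D)\subset\Sigma\cap\{|z|>1\}$, and a block $s$ on $K\oplus L\oplus K$ with the following properties.*

**(a)** *$\|s-t\oplus D\oplus t\|\le\nu$.*

**(b)** *There are $u,v\in L$ of norm at most $\sqrt\eta$ such that*
$$x'=(x/\sqrt2,\,u,\,x/\sqrt2),\qquad y'=(y/\sqrt2,\,v,\,y/\sqrt2)$$
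*satisfy $d(s;x',y')<\eta'$.*

**(c) Split.** *For all $a,b\in\mathcal N(t)$ there is $c\in\mathcal N(s)$ with $\|c-a\oplus0\oplus b\|\le\gamma$.*

**(d) Reach.** *There are $\mu>0$ and a finite set $\mathcal F\subset\mathcal N(s)$ with this property. If $\xi=(\xi_1,\xi_2,\xi_3)$ and $\zeta=(\zeta_1,\zeta_2,\zeta_3)$ satisfy*
$$\|\xi\|,\|\zeta\|\le2,\qquad\|\xi_3\|,\|\zeta_1\|\ge\tfrac15,\tag{2}$$
*then $\operatorname{Re}\langle c\xi,\zeta\rangle>\mu$ for some $c\in\mathcal F$.*

*Proof.* We make the choices in four steps, in the order given.

*Step 1: separate the two copies and correct the defect.* Choose $\delta\in(0,\nu/2)$ so small that $\lambda-\delta>\rho_0$ and $t_-=t-\delta$ satisfies
$$\|t_-\|<2,\qquad\|t_-^{-1}\|<1,\qquad d(t_-;x,y)<\eta.$$
Apply Lemma 3, with tolerance $\eta'/2$, to
$$G(z)=\tfrac12\langle(t_--z)^{-1}x,y\rangle+\tfrac12\langle(t-z)^{-1}x,y\rangle.$$
This gives $\rho,D',u,v$, and so determines $\|x'\|$ and $\|y'\|$. Put
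$$\Gamma=\{|z|=\rho\}\cup[\rho,\lambda].$$
This is a compact connected subset of $\Sigma\cap\{|z|>1\}$.

*Step 2: choose the polynomials.* Let $a=q_1(t)$ and $b=q_2(t)$, where $q_1(\lambda)=q_2(\lambda)=0$. By the Chinese remainder theorem there is a polynomial $q$ with
$$q(z)\equiv q_1(z+\delta)\pmod{(z-\lambda+\delta)^{\dim K}},\qquad q(z)\equiv q_2(z)\pmod{(z-\lambda)^{\dim K}}.$$
It vanishes at $\lambda-\delta$ and $\lambda$, and $q(t_-\oplus t)=a\oplus b$.

By Lemma 2 and the compactness of $\mathcal N(t)$, there is therefore a finite set $\mathcal P$ of polynomials such that:

- each $p\in\mathcal P$ has $p(\lambda)=0$ and $\|p\|_\Sigma\le\gamma/4$;
- for all $a,b\in\mathcal N(t)$, some $p\in\mathcal P$ has $\|p(t_-\oplus t)-a\oplus b\|\le\gamma/4$.

*Step 3: fix a tolerance that does not depend on $D$.* There is $\omega>0$ such that, for every normal matrix $D$ with spectrum in $\Gamma$, the matrix $s_0=t_-\oplus D\oplus t$ satisfies
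$$(1+\omega)\|\xi\|\le\|s_0\xi\|\le(2-\omega)\|\xi\|\quad\text{for all }\xi.$$
Suppose $\|s-s_0\|\le\theta\le\omega/2$. Then $\|s\|<2$ and $\|s^{-1}\|<1$, and the resolvent identity gives
$$\|(s-z)^{-1}-(s_0-z)^{-1}\|\le2\theta/\omega^2\qquad(|z|\le1).\tag{3}$$
Fix $0<\theta\le\min(\omega/2,\nu/2)$ so that (C) holds for $\mathcal P$ with tolerance $\gamma/4$, and so that
$$2\theta\omega^{-2}\|x'\|\|y'\|<\eta'/2.$$

*Step 4: define $s$.* Apply Lemma 1 to $t_-\oplus D'$ and $\Gamma$. We get a normal matrix $D''$ with spectrum in $\Gamma$, and a matrix $r'$ with spectrum $\{\lambda\}$, such that
$$\|r'-t_-\oplus D'\oplus D''\|<\theta/2.$$
Let $D=D'\oplus D''$, acting on $L$. Extend $u$ and $v$ by zero to vectors in $L$.

Choose an orthonormal basis $f_1,\dots,f_l$ of $K\oplus L$ in which $r'$ is upper triangular. Continue it by an orthonormal basis $f_{l+1},f_{l+2},\dots$ of the last summand $K$ in which $t$ is upper triangular. Change the entries of $r'\oplus t$ immediately above the diagonal, each by less than $\theta/2$, so that all of them are nonzero. Call the result $s$. Then $\sigma(s)=\{\lambda\}$ and $\|s-s_0\|<\theta$, so $s$ is a block.

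*Proof of (a).* We have $\|s-t\oplus D\oplus t\|\le\theta+\delta\le\nu$.

*Proof of (b).* We have
$$\langle(s_0-z)^{-1}x',y'\rangle=G(z)+\langle(D'-z)^{-1}u,v\rangle.$$
This has modulus less than $\eta'/2$ on the closed unit disc. Now apply (3).

*Proof of (c).* Given $a,b$, choose $p\in\mathcal P$ as in Step 2. Since $D$ is normal, $\|p(D)\|\le\gamma/4$. Hence $\|p(s_0)-a\oplus0\oplus b\|\le\gamma/4$, and by (C),
$$\|p(s)-a\oplus0\oplus b\|\le\gamma/2.$$
In particular $\|p(s)\|\le1+\gamma/2$. Take $c=p(s)/\max(1,\|p(s)\|)$.

*Proof of (d).* Suppose (2) holds. The last nonzero coordinate of $\xi$ in the basis $(f_j)$ has some index $i>l$. For $1\le k<i$, the last nonzero coordinate of $(s-\lambda)^k\xi$ has index $i-k$. These vectors therefore span $\operatorname{span}\{f_1,\dots,f_{i-1}\}$, which contains $K\oplus L\oplus0$.

Since $\zeta_1\ne0$, we get $\langle(s-\lambda)^k\xi,\zeta\rangle\ne0$ for some $k\ge1$. A suitable scalar multiple $c$ of $(s-\lambda)^k$ lies in $\mathcal N(s)$ and satisfies $\operatorname{Re}\langle c\xi,\zeta\rangle>0$.

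Thus the open sets $\{(\xi,\zeta):\operatorname{Re}\langle c\xi,\zeta\rangle>1/m\}$, for $c\in\mathcal N(s)$ and $m\ge1$, cover the compact set defined by (2). A finite subcover gives $\mathcal F$ and $\mu$. ∎

## 4. The counterexample

### 4.1 The tower

Put $\eta_n=4^{-n-2}$. Start with $K_0=\mathbb C^2$, $t_0=\lambda I$ and $\mu_0=1$. Let $x_0,y_0$ be the standard basis vectors, so that $d(t_0;x_0,y_0)=0$.

Suppose we have a block $t_n$ on $K_n$, vectors with $d(t_n;x_n,y_n)<\eta_n$, and positive numbers $\mu_0,\dots,\mu_n$. Proceed as follows.

1. Put $\gamma_n=2^{-n-3}\min(\mu_0,\dots,\mu_n)$.
2. By Lemma 2 and compactness, choose a finite set $\mathcal P_n$ of polynomials, each with $\|p\|_\Sigma\le\gamma_n/2$, such that every element of $\mathcal N(t_n)$ is within $\gamma_n/2$ of some $p(t_n)$ with $p\in\mathcal P_n$.
3. Let $\theta_n$ be given by (C) for $\mathcal P_n$ and tolerance $\gamma_n/2$. Put $\nu_n=2^{-n-1}\min(\kappa/2,\theta_0,\dots,\theta_n)$.
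4. Apply Proposition 4 with $(\eta,\eta',\gamma,\nu)=(\eta_n,\eta_{n+1},\gamma_n,\nu_n)$.

This produces $D_{n+1}$ on $L_{n+1}$, a block $t_{n+1}$ on $K_{n+1}=K_n\oplus L_{n+1}\oplus K_n$, vectors $x_{n+1},y_{n+1}$, a finite set $\mathcal F_{n+1}$, and a number $\mu_{n+1}$. For every $n$,
$$\sum_{j\ge n}\gamma_j\le\frac{\mu_n}4,\qquad\sum_{j\ge n}\nu_j\le\min\Big(\frac\kappa2,\theta_n\Big).\tag{4}$$

### 4.2 The limit operator

Let $H_n=L^2([0,1);K_n)$. Embed $H_n$ isometrically in $H_{n+1}$ by identifying $f$ with
$$\tau\longmapsto\frac1{\sqrt2}\Big(f\big(\tfrac\tau2\big),\ 0,\ f\big(\tfrac{\tau+1}2\big)\Big).\tag{5}$$
The image is $L^2([0,1);K_n\oplus0\oplus K_n)$. Let $H$ be the completion of $\bigcup H_n$. For every $n$,
$$H=H_n\oplus\bigoplus_{j>n}L^2([0,1);L_j).\tag{6}$$

Call a function *dyadic of level $k$* if it is constant on each interval $[i2^{-k},(i+1)2^{-k})$. The identification (5) lowers a positive level by one. Regard $K_n$ as the space of constant functions in $H_n$. Then the spaces $K_n$ increase, and their union contains every dyadic function in every $H_m$. Hence $\bigcup K_n$ is dense in $H$.

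Let $T_n$ act on the summands in (6) pointwise by $t_n$ and by the $D_j$, respectively. Then $T_n$ is invertible, $\|T_n\|\le2$ and $\|T_n^{-1}\|\le1$. On $H_{n+1}$, the operator $T_n$ acts pointwise by $t_n\oplus D_{n+1}\oplus t_n$. On $H_{n+1}^\perp$ it agrees with $T_{n+1}$. By (a),
$$\|T_{n+1}^{-1}-T_n^{-1}\|\le\|T_{n+1}-T_n\|\le\nu_n.$$
So $T_n\to T$ and $T_n^{-1}\to A$ in norm, where
$$A=T^{-1},\qquad\|A\|\le1,\qquad\|T\|\le2,\qquad\|T-T_n\|\le\theta_n.$$

The operator $T_0$ is normal with spectrum in $\{1\le|z|\le\lambda\}$. Thus $T_0^{-1}$ is within $\kappa/2$ of a unitary $W$. By (4),
$$\|A-W\|\le\kappa.\tag{7}$$

### 4.3 The operator $A$ is intransitive

By (b) and (5), both $\|x_{n+1}-x_n\|$ and $\|y_{n+1}-y_n\|$ are at most $2^{-n-2}$. Hence $x_n\to x$ and $y_n\to y$, with $\|x\|,\|y\|\ge1/2$. By (1),
$$|\langle T_n^{-k}x_n,y_n\rangle|<\eta_n\qquad(k\ge1).$$
Letting $n\to\infty$ gives $\langle A^kx,y\rangle=0$ for all $k\ge1$. Put
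$$g=Ax,\qquad M=\overline{\mathcal K(A,g)}.$$
Then $0\ne g\in M$ and $0\ne y\perp M$. So $M$ is a nontrivial closed invariant subspace of $A$.

### 4.4 The operator $T$ is transitive

Let $a$ be a bounded measurable function from $[0,1)$ to the matrices on $K_n$. Write $\Pi_n(a)$ for the operator that acts as pointwise multiplication by $a$ on $H_n$ and as zero on $H_n^\perp$.

**Lemma 5.** *If $a$ is dyadic with values in $\mathcal N(t_n)$, there is a polynomial $p$ with*
$$\|p(T)-\Pi_n(a)\|\le\sum_{j\ge n}\gamma_j.$$

*Proof.* We use induction on the level, for all $n$ simultaneously.

If $a$ is constant, choose $p\in\mathcal P_n$ with $\|p(t_n)-a\|\le\gamma_n/2$. Each $D_j$ is normal with spectrum in $\Sigma$, so $\|p(D_j)\|\le\gamma_n/2$. Hence $\|p(T_n)-\Pi_n(a)\|\le\gamma_n/2$. Also $\|p(T)-p(T_n)\|\le\gamma_n/2$, by the choice of $\theta_n$.

Now let $a$ have level $k\ge1$. By (5), $\Pi_n(a)=\Pi_{n+1}(a')$, where
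$$a'(\tau)=a\big(\tfrac\tau2\big)\oplus0\oplus a\big(\tfrac{\tau+1}2\big)$$
has level $k-1$. Apply (c) to each value of $a'$. This gives a function $a''$ of level $k-1$, with values in $\mathcal N(t_{n+1})$, such that $\sup_\tau\|a'(\tau)-a''(\tau)\|\le\gamma_n$. Apply the induction hypothesis to $a''$. ∎

Suppose that $T$ has a nontrivial closed invariant subspace. Take a unit vector $\xi$ in it and a unit vector $\zeta$ orthogonal to it. Then $\langle p(T)\xi,\zeta\rangle=0$ for every polynomial $p$. By Lemma 5 and (4),
$$|\langle\Pi_n(a)\xi,\zeta\rangle|\le\mu_n/4\tag{8}$$
for every $n$ and every dyadic $a$ with values in $\mathcal N(t_n)$.

A measurable function with finitely many values is a limit in measure of dyadic functions with values in the same finite set. By dominated convergence, (8) therefore holds for every measurable $a$ with finitely many values in $\mathcal N(t_n)$.

Choose $n\ge1$ and unit vectors $\xi^0,\zeta^0\in K_{n-1}$ with $\|\xi-\xi^0\|<1/4$ and $\|\zeta-\zeta^0\|<1/4$. As elements of $K_n$, these two vectors have first and third components of norm $1/\sqrt2$.

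Let $\xi(\cdot)$ and $\zeta(\cdot)$ be the orthogonal projections of $\xi$ and $\zeta$ onto $H_n$. By Chebyshev's inequality, the set
$$\Omega=\{\tau:\ \|\xi(\tau)-\xi^0\|\le\tfrac12,\ \|\zeta(\tau)-\zeta^0\|\le\tfrac12\}$$
has measure at least $1/2$. Since $1/\sqrt2-1/2>1/5$, the pair $(\xi(\tau),\zeta(\tau))$ satisfies (2) for every $\tau\in\Omega$.

Enumerate $\mathcal F_n$. For $\tau\in\Omega$, let $a(\tau)$ be its first element satisfying
$$\operatorname{Re}\langle a(\tau)\xi(\tau),\zeta(\tau)\rangle>\mu_n.$$
Such an element exists by (d). Put $a(\tau)=0$ outside $\Omega$. Then $a$ is measurable with finitely many values, and
$$\operatorname{Re}\langle\Pi_n(a)\xi,\zeta\rangle\ge\mu_n/2.$$
This contradicts (8).

Thus $T=A^{-1}$ is transitive while $A$ is not. This answers Halmos's third problem.

## 5. Completion of the proof of Theorem A

It remains to place $A$ near the bilateral shift. We use the following theorem of Halmos [Ha2]: *on a separable Hilbert space, every isometry whose range has codimension one is a norm limit of unilateral shifts of multiplicity one.*

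The space $AM$ is closed, and $M=AM+\mathbb Cg$. Since $A^{-1}$ is transitive, $AM\ne M$. Thus $AM$ has codimension one in $M$, and $x=A^{-1}g\notin M$. In other words, $Af=g$ is not Krylov solvable.

On $H=M\oplus M^\perp$, write
$$A=\begin{pmatrix}A_1&C\\0&A_2\end{pmatrix}.$$
The space $\ker A_2=A^{-1}M\ominus M$ is one-dimensional. Its image under $A$ is the Krylov intersection.

By (7), $A_1=A|_M$ and $A_2^*=A^*|_{M^\perp}$ are contractions bounded below by $1-\kappa$. By polar decomposition, each is within $\kappa$ of an isometry whose range has codimension one. So there are orthonormal bases $(e_n)_{n\ge0}$ of $M$ and $(e_n)_{n<0}$ of $M^\perp$ such that
$$\|A_1-S_+\|\le2\kappa,\qquad\|A_2^*-S_-\|\le2\kappa.$$
Here $S_+e_n=e_{n+1}$ for $n\ge0$, and $S_-e_n=e_{n-1}$ for $n<0$. After multiplying the second basis by a unimodular constant, we may assume that $c=\langle Ae_{-1},e_0\rangle\ge0$.

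Both $A^*A$ and $AA^*$ are within $2\kappa$ of $I$. Their off-diagonal entries give $\|A_1^*C\|\le2\kappa$ and $\|CA_2^*\|\le2\kappa$. Hence $\|S_+^*C\|\le4\kappa$ and $\|CS_-\|\le4\kappa$. The projections $I-S_+S_+^*$ and $I-S_-S_-^*$ have ranges $\mathbb Ce_0$ and $\mathbb Ce_{-1}$. It follows that
$$\|C-c\langle\,\cdot\,,e_{-1}\rangle e_0\|\le8\kappa.$$

Therefore $A$ is within $10\kappa$ of the weighted shift that sends $e_{-1}$ to $ce_0$ and every other $e_n$ to $e_{n+1}$. Since $\|Ae_{-1}\|\ge1-\kappa$, we have $1-11\kappa\le c\le1$. Thus $\|A-U\|\le21\kappa$, and $M=\ell^2_+$ in this basis. Choosing $\kappa<\varepsilon/21$ proves Theorem A. ∎

## 6. Proof of Theorem B

This section is independent of Sections 2–5. Let $B$ be multiplication by the variable on $K=L^2[0,1]$. Let $F_n$ be the space of polynomials of degree less than $n$, with $F_0=\{0\}$. Then $F_n$ and $hF_n$ are the $n$-th Krylov subspaces of $B$ with starting vectors $1$ and $h$.

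Let $\mathcal G$ be the set of zero-free functions in the complex Banach space $C[0,1]$. It is open, so it is a Baire space. For $h\in\mathcal G$, the space $\mathcal K(B,h)=\bigcup hF_n$ is dense in $K$.

Polynomials without real roots are dense in $K$. We can therefore fix a sequence $(u_j)_{j\ge1}$ in $\mathcal G$ that lies in the unit sphere of $K$ and is dense there.

### 6.1 Two chains of Krylov subspaces that almost meet

For $h\in\mathcal G$, $n\ge2$ and a unit vector $v\in F_n$, put
$$\alpha=\operatorname{dist}(v,hF_n),\qquad\beta=\min\{\operatorname{dist}(w,hF_n):\ w\in F_n,\ w\perp v,\ \|w\|=1\}.$$
Note that $\beta\le1$. Let $\mathcal O_j$ be the set of $h\in\mathcal G$ for which some $n>j$ and some unit vector $v\in F_n$ satisfy
$$\|v-u_j\|<1/j,\qquad\alpha<\beta/j.\tag{9}$$
The orthogonal projection onto $hF_n$ depends continuously on $h$, so $\mathcal O_j$ is open.

To see that $\mathcal O_j$ is dense, let $h_0\in\mathcal G$. Choose polynomials $p,q\in\mathcal G$ uniformly close to $u_j$ and $u_j/h_0$, respectively. By a small perturbation of $p$, arrange that $p$ and $q$ are coprime and that $n=1+\max(\deg p,\deg q)>j$. The solution $h=p/q$ of the inverse problem $q(B)h=p$ is uniformly close to $h_0$.

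If $a=hb$ with $a,b\in F_n$, then $aq=bp$. By coprimality, $a=pr$ and $b=qr$ for a polynomial $r$, and the degree bound makes $r$ constant. Hence $F_n\cap hF_n=\mathbb Cp$. For $v=p/\|p\|$ we get $\alpha=0<\beta$, so (9) holds. This proves density.

By Baire's theorem, fix $h\in\bigcap_j\mathcal O_j$, with corresponding data $n_j,v_j,\alpha_j,\beta_j$. Every unit vector of $K$ is the limit of a subsequence of $(v_j)$.

### 6.2 Two operator ranges

Choose a positive decreasing sequence $(s_n)_{n\ge1}$ such that
$$s_{n_j+1}/s_{n_j}\le\beta_j/j\qquad\text{for all }j.$$
This is possible because each integer equals $n_j$ for only finitely many $j$.

Let $S$ act as $s_n$ on $F_n\ominus F_{n-1}$. Let $R$ act as $s_n$ on $hF_n\ominus hF_{n-1}$. Both operators are bounded, positive and injective, so their ranges are dense. These ranges are the closures of $\mathcal K(B,1)$ and $\mathcal K(B,h)$ in the graph norms of $S^{-1}$ and $R^{-1}$, respectively.

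Suppose that $X$ leaves both ranges invariant. By the closed graph theorem, $S^{-1}XS$ and $R^{-1}XR$ are bounded. Let $C_0$ bound their norms and $\|X\|$.

Fix $j$, and let $P$ and $Q$ be the orthogonal projections onto $F_{n_j}$ and $hF_{n_j}$. Then
$$\|P^\perp XP\|\le\|P^\perp S\|\,\|S^{-1}XS\|\,\|S^{-1}P\|\le C_0\beta_j/j.$$
In the same way, $\|Q^\perp XQ\|\le C_0\beta_j/j$. Consequently
$$\|Q^\perp Xv_j\|\le\|Q^\perp XQ\|+C_0\alpha_j\le2C_0\beta_j/j.$$

Write $Xv_j=c_jv_j+w_j+P^\perp Xv_j$, where $c_j=\langle Xv_j,v_j\rangle$ and $w_j\in F_{n_j}\ominus\mathbb Cv_j$. Applying $Q^\perp$ gives
$$\beta_j\|w_j\|\le\|Q^\perp w_j\|\le\|Q^\perp Xv_j\|+C_0\alpha_j+\|P^\perp Xv_j\|\le4C_0\beta_j/j.$$
Hence
$$\|Xv_j-\langle Xv_j,v_j\rangle v_j\|\le5C_0/j.$$
Passing to limits along subsequences, we find that every unit vector is an eigenvector of $X$. So $X$ is scalar, which proves part 1.

### 6.3 Three closed subspaces

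In $K\oplus K$, take the graphs of $0$, $S$ and $-R$. The operators $S$, $R$ and $S+R$ are injective with dense range. Hence any two of the graphs have zero intersection and dense sum.

An operator leaving the first graph invariant has the form
$$\begin{pmatrix}Z&Y\\0&X\end{pmatrix}.$$
It leaves the other two invariant exactly when
$$XS=S(Z+YS),\qquad XR=R(Z-YR).$$
In that case $X$ leaves the ranges of $S$ and $R$ invariant, so $X=cI$ by part 1. Injectivity of $S$ and $R$ gives $Z+YS=cI=Z-YR$. Therefore $Y(S+R)=0$, so $Y=0$ and $Z=cI$. This proves part 2. ∎

## References

[An] Anthropic, counterexample to the invariant subspace problem on $\ell^2$, with a Lean 4 formalization, 2 December 2026. Cited through [MG], where it is reference [1].

[Br] S. W. Brown, *Some invariant subspaces for subnormal operators*, Integral Equations Operator Theory 1 (1978), 310–333.

[CM] N. A. Caruso, A. Michelangeli, *Krylov solvability of unbounded inverse linear problems*, Integral Equations Operator Theory 93 (2021).

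[CMN] N. A. Caruso, A. Michelangeli, P. Novati, *On Krylov solutions to infinite-dimensional inverse linear problems*, Calcolo 56 (2019).

[DWY] A. Dong, W. Wu, W. Yuan, *On small subspace lattices in Hilbert space*, J. Aust. Math. Soc., doi:10.1017/S1446788713000384.

[EW] M. Enomoto, Y. Watatani, *Relative position of three subspaces in a Hilbert space*, arXiv:1407.6852.

[FHJZ] J. Fang, B. Hou, C. Jiang, Y. Zhang, *The invariant subspace problem and Rosenblum operators II*, arXiv:2610.11202.

[FJKP] C. Foias, I. B. Jung, E. Ko, C. Pearcy, *Transitive operators and a problem of Halmos*, Indiana Univ. Math. J. 56 (2007), 119–133.

[Ha1] P. R. Halmos, *Ten problems in Hilbert space*, Bull. Amer. Math. Soc. 76 (1970), 887–933.

[Ha2] P. R. Halmos, *Limits of shifts*, Acta Sci. Math. (Szeged) 34 (1973), 131–139.

[He] D. A. Herrero, *Normal limits of nilpotent operators*, Indiana Univ. Math. J. 23 (1974), 1097–1108.

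[HLR] D. W. Hadwin, W. E. Longstaff, P. Rosenthal, *Small transitive lattices*, Proc. Amer. Math. Soc. 87 (1983), 121–124.

[HRR] K. J. Harrison, H. Radjavi, P. Rosenthal, *A transitive medial subspace lattice*, Proc. Amer. Math. Soc. 28 (1971), 119–121.

[JJW] K. Ji, C. Jiang, Z. Wang, *Geometric operators and the third problem of Halmos*, arXiv:2610.12857.

[JW] K. Ji, Z. Wang, *Riccati equations and the third problem of Halmos*, arXiv:2610.39605.

[Lo] W. E. Longstaff, *Small transitive families of subspaces*, survey talk abstract, fourier.math.uoc.gr/~seminar/longstaff.html.

[MG] D. Mathur, D. Gupta, *Quasinilpotent counterexamples to the invariant subspace problem on reflexive $L^p$ spaces*, arXiv:2612.12033.

[P] *Invariant subspaces for perturbed subnormal operators and their square roots*, arXiv:2612.12242.

[Wo] J. Wolff, *Sur les séries $\sum A_k/(z-\alpha_k)$*, C. R. Acad. Sci. Paris 173 (1921).
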